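\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\A{\mathbb{A}}
\newcommand\T{\mathbb{T}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\Pp{\mathbb{P}^1}
\newcommand\M{\mathcal{M}}
\newcommand\Mh{\widehat{\mathcal{M}}}
\newcommand\G{\mathcal{G}}
\newcommand\D{\mathcal{D}}
\newcommand\Nc{\mathcal{N}}
\newcommand\Hc{\mathcal{H}}
\newcommand\Sc{\mathcal{S}}
\newcommand\Gal{\mathrm{Gal}}
\newcommand\tw{\mathrm{tw}}
\newcommand\vol{\mathrm{vol}}

\title{Equidistribution of Galois orbits of directed ribbon graphs and of square-tiled surfaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

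\begin{document}
\maketitle

\begin{abstract}
The integer points of the moduli space of four-valent directed metric ribbon graphs are \textit{dessins d'enfants}, so the absolute Galois group permutes them. We prove that, for a fixed topological type and large boundary lengths, the Galois orbit of almost every integer point is equidistributed for the natural volume form. We prove the same result for square-tiled surfaces in the principal stratum and the Masur--Veech measure. The proof combines the arithmetic Hodge index theorem on Hurwitz curves, a bound for the $p$-adic radii of deformations of covers, and an ergodicity theorem that we deduce from Barazer's acyclic decomposition.
\end{abstract}

\tableofcontents

\section{Introduction:}

Volumes of moduli spaces of ribbon graphs and of translation surfaces can be computed by counting integer points \cite{Nor,EO,Zor}. These points are covers of a fixed curve with fixed branch points. They are therefore algebraic, and $\Gal(\overline\Q/\Q)$ acts on them. Describing the orbits of this action has been the central problem on dessins d'enfants since Grothendieck's \textit{Esquisse} \cite{Gro}. Much is known about invariants that separate orbits \cite{LZ,Zap} and about the primes that ramify in fields of moduli \cite{Bec,Wew2}. The action on square-tiled surfaces was studied in \cite{Loc,Mol}. As far as we know, there is no result that says where, in the moduli space, the conjugates of a typical dessin lie. We answer this question for the dessins counted by S.~Barazer in \cite{Bar}, and for square-tiled surfaces with simple zeros. In both cases the volume form turns out to be the limit distribution of a single typical Galois orbit.

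\paragraph{Directed ribbon graphs and dessins d'enfants:}
A ribbon graph is \textit{directed} if its edges are oriented so that each boundary component runs along all its edges (a positive boundary) or against all of them (a negative boundary). Fix $g\ge0$ and $n^+,n^-\ge1$, and put
\[
n=n^++n^-,\qquad k=2g-2+n,\qquad m=4g-3+n.
\]
We assume $k\ge2$. Let $\M$ be the space of connected four-valent directed metric ribbon graphs of genus $g$ with $n^\pm$ labeled boundaries of each sign. Such a graph has $k$ vertices. The space $\M$ is the disjoint union of finitely many open cells $\R_{>0}^{2k}/\mathrm{Aut}(R)$, one for each combinatorial graph $R$.

Let $L=(L^+|L^-)$ be a vector of positive numbers with $\sum L_i^+=\sum L_j^-=d$. The graphs with boundary lengths $L$ form a set $\M(L)$ of dimension $m$. It carries the Lebesgue measure normalized by the integer lattice. Its volume $V(L)=\sum_RV_R(L)$ is the function computed in \cite{Bar}. We denote by $\mu_L$ this measure divided by $V(L)$.

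When $L$ is integral, let $\D(L)$ be the set of integer points of $\M(L)$. It is also the set of isomorphism classes of maps $f:C\to\Pp$ of genus $g$, with labeled zeros of orders $L^+$ and labeled poles of orders $L^-$, whose other critical points are simple and lie over $1$. The graph is $f^{-1}(\{|w|=1\})$ with the metric $|d\arg f|/2\pi$. For a number field $K\subset\overline\Q\subset\C$, we write $O_K(x)$ for the orbit of $x$ under $\Gal(\overline\Q/K)$. We write $x/d$ for the graph $x$ with its lengths divided by $d$.

\begin{thm}\label{thm_dessins}
Let $\varphi$ be a bounded continuous function on $\M$ and let $\eta>0$. As $d\to\infty$,
\[
\frac1{\#\D(L)}\sum_{x\in\D(L)}\Big|\frac1{\#O_K(x)}\sum_{y\in O_K(x)}\varphi(y/d)-\int\varphi\,d\mu_{L/d}\Big|\longrightarrow0,
\]
uniformly over the integer vectors $L$ with all entries at least $\eta d$, and over the number fields $K$ of degree at most $d^{1/3}$.
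\end{thm}

The main case is $K=\Q$. There is no average over $L$ and no arithmetic condition on $L$. Taking for $\varphi$ the indicator function of a cell gives the following.

\begin{cor}
Fix a four-valent directed ribbon graph $R$. For all $x\in\D(L)$ outside a set of density $o(1)$, the proportion of Galois conjugates of $x$ with underlying graph $R$ is $V_R(L)/V(L)+o(1)$.
\end{cor}

In the same way, for almost all $x$ the conjugates of the underlying marked curve are equidistributed in $\M_{g,n}(\C)$ for the image of $\mu_{L/d}$. Exceptional points do exist. If $f\in\D(L)$, then $f^j\in\D(jL)$ has an orbit of bounded size as $j\to\infty$.

\paragraph{Square-tiled surfaces:}
Let $g\ge2$, and let $\Hc$ be the stratum of Abelian differentials of genus $g$ with simple zeros. Let $\nu$ be the Masur--Veech probability measure on the locus $\Hc_1$ of area one. Identify $\C/\Z[i]$ with the elliptic curve $\T:y^2=x^3-x$. A square-tiled surface is a cover of $\T$ branched only over the origin, so $\Gal(\overline\Q/\Q)$ acts on the set $\Sc(d)$ of square-tiled surfaces in $\Hc$ with at most $d$ squares. We write $\bar y$ for the surface $y$ rescaled to area one.

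\begin{thm}\label{thm_origami}
Let $\varphi$ be a bounded continuous function on $\Hc_1$. As $d\to\infty$,
\[
\frac1{\#\Sc(d)}\sum_{x\in\Sc(d)}\Big|\frac1{\#O_K(x)}\sum_{y\in O_K(x)}\varphi(\bar y)-\int\varphi\,d\nu\Big|\longrightarrow0,
\]
uniformly over the number fields $K$ of degree at most $d^{1/3}$.
\end{thm}

\paragraph{Method and earlier work:}
The known equidistribution theorems for points of small height \cite{SUZ,Bil,Yua,Gau} require one fixed height for which the points are almost minimal. We know of no such height for dessins, and we proceed differently. Moving some of the critical values of a cover draws an algebraic curve $Y$ in a Hurwitz space. The integer points lie in one fiber of the critical value map of $Y$, and they are very dense on $Y(\C)$. The proof has three ingredients.
\begin{enumerate}
\item A Galois invariant function on this fiber defines a divisor on $Y$. By the Hodge index theorem, it cannot correlate with a slowly varying function of mean zero, provided the points are well separated $p$-adically (Proposition \ref{prop_sieve}).
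\item On average, the points are well separated. The total loss over all primes is $O(\log^2d)$ per point (Proposition \ref{prop_radii}).
\item It follows that every weak limit of Galois invariant functions is invariant under the twist flows of \cite{Bar}. We prove that these flows together are ergodic (Proposition \ref{prop_ergodic}).
\end{enumerate}

Controlling a discrepancy by a Dirichlet energy is a known idea. It is used by Favre and Rivera-Letelier on $\Pp$ \cite{FRL}, and its link with the Hodge index theorem on a fixed curve appears in \cite{Bos} and \cite[\S3.4]{CL}. Here the curve changes with $d$, and the second ingredient is what makes the estimate uniform. Counting tame covers by degeneration is also classical \cite{Wew1,BO}. For square-tiled surfaces the third ingredient is replaced by the ergodicity of the absolute period foliation, due to McMullen \cite{McM}, Calsamiglia, Deroin and Francaviglia \cite{CDF}, and Hamenst\"adt \cite{Ham}. For related results on forms with simple poles, see \cite{CD}.

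We obtain no rate of convergence, and we do not prove that there is a single large orbit. We also do not treat other strata, because our $p$-adic estimate uses that the critical points are simple.

\paragraph{Plan of the paper:}
\begin{enumerate}
\item In Section \ref{sec_graphs} we recall the acyclic decomposition and count integer points.
\item In Section \ref{sec_ergodic} we prove the ergodicity of the twist flows.
\item In Section \ref{sec_padic} we bound the $p$-adic radii of deformations of covers.
\item In Section \ref{sec_hodge} we prove the inequality for Galois invariant functions.
\item In Sections \ref{sec_dessins} and \ref{sec_origami} we prove Theorems \ref{thm_dessins} and \ref{thm_origami}.
\end{enumerate}
Implied constants may depend on the topological type, on $\eta$ and on the test functions, but never on $d$, $L$, $K$ or a prime $p$.

\section{Directed ribbon graphs, twists and integer points:}\label{sec_graphs}

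\subsection{Chords and acyclic coordinates}

\paragraph{Chords:}
Let $\Mh$ be the space of graphs of $\M$ with vertices labeled by $\{1,\dots,k\}$. We keep the notation $\mu_L$ for the probability measure on $\Mh(L)$. The positive boundary of a graph is a union $X$ of oriented circles of lengths $L_i^+$. Each edge appears once in $X$. Each vertex $v$ appears twice, at two points that form the \textit{chord} $v$.

To \textit{switch} a chord is to cut the circles at its two ends, and to join the arc arriving at each end to the arc leaving the other. A switch either merges two circles or splits one. For $I\subset\{1,\dots,k\}$, let $X_I$ be the union of circles obtained by switching the chords in $I$. Switching all the chords gives the negative boundary. Conversely, the graph is determined by $X$, by its $k$ chords with distinct ends, and by the labels of the negative boundaries.

\paragraph{Twist flows:}
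For $I$ non-empty and proper, define $\tw_I^t$ as follows. Keep the chords in $I$, and translate the ends of all the other chords by $t$ along $X_I$. The result is a point of $\Mh$ with the same boundary lengths, unless two ends coincide. The set of pairs $(t,x)\in\R\times\Mh$ where $\tw_I^t(x)$ is defined is open, and the map is continuous there. Up to sign, this is the twist flow along the multi-curve $\Gamma_I^+$ of \cite{Bar}.

\paragraph{Acyclic coordinates:}
Choose an order $v_1,\dots,v_k$ on the labels, and switch the chords one at a time. The circles that appear are the edges of a connected trivalent acyclic directed graph $\G$. Its vertices are the $k$ steps and its legs are the boundaries. It has $m-g$ internal edges and $g$ independent cycles.

An internal edge $\gamma$ has a length $\ell_\gamma$. At each vertex of $\G$, one of the three lengths is the sum of the two others. The positive solutions $\ell$ form an open polytope $\Lambda_\G(L)$, possibly empty, in an affine space directed by $H_1(\G,\R)$. The edge $\gamma$ also has a twist $\tau_\gamma\in\R/\ell_\gamma\Z$. This is the position of an end of the chord that destroys $\gamma$, measured from an end of the chord that created it. When there are two ends to choose from, we fix the choice by ordering the two inputs or outputs of the step.

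\begin{prop}[{Barazer \cite{Bar}}]\label{prop_coord}
Up to null sets, $\Mh(L)$ is the disjoint union over $\G$ of the spaces
\[
\Big\{(\ell,\tau):\ \ell\in\Lambda_\G(L),\ \tau\in{\prod}_\gamma\R/\ell_\gamma\Z\Big\}\Big/\mathrm{Aut}(\G),
\]
and $\mu_L$ is proportional to $d\ell\,d\tau$. For $I=\{v_1,\dots,v_j\}$, the flow $\tw_I^t$ adds $t$ to $\tau_\gamma$ if $\gamma$ is a circle of $X_I$, and fixes the other coordinates.
\end{prop}

This is the acyclic decomposition \cite[Theorem 3]{Bar} together with its measure. In terms of chords it can be checked directly. The data $(\G,\ell,\tau)$ place the chords one after the other, and the ends are distinct for almost every $\tau$. The correspondence is locally given in both directions by linear formulas with integer coefficients, so it matches the Lebesgue measures. In particular, each $\tw_I^t$ is defined almost everywhere and preserves $\mu_L$.

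\begin{rem}\label{rem_positive}
We have $V(L)>0$ for every positive $L$. Indeed, one can merge all the positive boundaries, then split and merge $g$ times, and finally split into the negative boundaries. If $n^+\ge2$, the first step can be any prescribed merge.
\end{rem}

\subsection{Integer points}

Let $L$ be integral, and let $E$ be the set of integer points of $\Mh(L)$. Let $\Nc$ be the set of isomorphism classes of covers of $\Pp$ with zeros and poles as before, and with $k$ simple critical values at fixed points $0<\lambda_1<\dots<\lambda_k$. Cut such a cover over circles $|w|=\mathrm{const}$ separating the $\lambda_j$. This describes $\Nc$ by the data $(\G,\ell,\tau)$ with $\ell$ and $\tau$ integral, as in \cite{CJM}. We call the $\ell_\gamma$ and the $L_i^\pm$ the \textit{widths} of the cover. They are at most $d$. Sliding all the $\lambda_j$ to $1$ identifies $E$ with the subset of $\Nc$ where the $2k$ ends of the chords are distinct.

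\begin{lem}\label{lem_count}
Let $d\to\infty$ with $L/d\to L_\infty$, where $L_\infty$ has positive entries.
\begin{enumerate}
\item We have $\#\Nc=O(d^m)$ and $\#\Nc-\#E=O(d^{m-1})$.
\item We have $\#E\asymp d^m$. The uniform probability measure on $E/d$ and the measure $\mu_{L/d}$ both converge weakly to $\mu_{L_\infty}$.
\item The map $E\to\D(L)$ is $k!$-to-one outside $O(d^{m-1})$ points.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For each $\G$ there are $g$ free lengths and $m-g$ twists, all bounded by $d$. If an end of a chord coincides with an end of an earlier chord, it lies on an internal edge $\gamma$. Given the other parameters, $\tau_\gamma$ then has $O(1)$ possible values.

(2) The dual of a graph $R$ is a connected bipartite quadrangulation. The cell of $R$ in $\Mh(L)$ is the set of positive weights on its edges with prescribed sums at its vertices. This is the positive part of an affine space, whose integer points form a coset of a lattice that depends only on $R$. So the statement follows from Riemann sums and Remark \ref{rem_positive}, provided no edge length vanishes identically on the affine space of $L_\infty$. An edge length is constant on this space only if the dual edge is a bridge. The face containing a bridge consists of its two sides and of two closed walks of even length. Since the face has degree four, one of these walks is empty. The bridge therefore ends at a leaf, and its length is an entry of $L_\infty$, which is positive.

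(3) It suffices to show that a non-trivial automorphism of $R$ acts non-trivially on the tangent space of its cell. This space is $H^1(C,P;\R)$, where $P$ is the set of vertices. An automorphism acting trivially on it fixes $P$ pointwise and acts trivially on $H^1(C)$. It has at least $k+n\ge4$ fixed points and Lefschetz number $2-2g$, so it is the identity.
\end{proof}

\section{Ergodicity of the twist flows:}\label{sec_ergodic}

\begin{prop}\label{prop_ergodic}
Let $L$ be any positive vector. A bounded measurable function on $\Mh(L)$ that is invariant under all the $\tw_I^t$ is constant almost everywhere.
\end{prop}

We say that a function is \textit{untwisted} if, for every order on the labels, it agrees almost everywhere with a function of $(\G,\ell)$. The proposition follows from the next two lemmas.

\begin{lem}
An invariant function is untwisted.
\end{lem}

\begin{proof}
Fix an order and a graph $\G$. The flows associated with the initial segments of the order act by translations on each torus $\prod_\gamma\R/\ell_\gamma\Z$. Consider a character $\exp(2\pi i\sum a_\gamma\tau_\gamma/\ell_\gamma)$ with $a_\gamma\in\Z$. By Proposition \ref{prop_coord}, it is invariant exactly when $(a_\gamma/\ell_\gamma)$ is a circulation on the internal edges of $\G$. We show that this fails for almost every $\ell$ when $a\ne0$.

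Otherwise the equations of a circulation hold identically in $\ell$, as equations between rational functions. The support of $a$ contains a simple cycle of $\G$. Deform $\ell$ along this cycle, so that the lengths of its edges become $\ell_\gamma\pm t$. At a vertex of the cycle, let $\ell_1(t)$ and $\ell_2(t)$ be the lengths of the two edges of the cycle. Then $a_1/\ell_1(t)\pm a_2/\ell_2(t)$ is constant, with $a_1a_2\neq0$. So $\ell_1$ and $\ell_2$ vanish at the same $t$. The third length at this vertex is their sum or their difference, and it does not depend on $t$. It is therefore zero, a contradiction.
\end{proof}

\begin{lem}
An untwisted function $u$ is constant almost everywhere.
\end{lem}

\begin{proof}
We use induction on $k$, for all types and all positive $L$. For $k=1$ the moduli space is a point. Reversing the direction exchanges $n^+$ and $n^-$, reverses the orders, and preserves untwisted functions. So we may assume $n^+\ge n^-$.

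\textit{Two vertices.} In type $(0,3,1)$ we have $u=u_1(P_1)=u_2(P_2)$, where $P_v$ is the pair of circles joined by the chord $v$. Every choice of $P_1\ne P_2$ has positive measure, so $u$ is constant.

In type $(0,2,2)$, the function $u$ is constant on the set where the chord $v$ joins the two positive circles. By connectedness these two sets, for $v=1,2$, cover $\Mh(L)$. Their intersection has positive measure. Indeed, it is described by $0<y<L_1^+$, $0<z<L_2^+$ and $y+z=L_1^-$.

In type $(1,1,1)$ there are two crossing chords on one circle. We have $u=u_1(y_1)=u_2(y_2)$, where $y_v$ is the length of the shorter arc cut by the chord $v$. The pair $(y_1,y_2)$ has a positive density on $(0,d/2)^2$, so $u$ is constant.

\textit{Pieces.} Given an order, a block of consecutive steps forms a directed graph, possibly disconnected. We call a connected component with at least one vertex a \textit{piece}. By Proposition \ref{prop_coord}, the measure disintegrates over the parameters outside a piece, including the lengths and twists of its boundary. The conditional measure is the one of the moduli space of the piece. Reordering the vertices of the piece does not change the graph or the lengths outside it. So, for almost every value of the outside parameters, $u$ restricts to an untwisted function of the piece.

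\textit{At least three vertices.} Switch the chord $1$ first, and apply the induction hypothesis to the remaining pieces. We find that $u$ depends only on the first step, that is, on the circles it destroys, the lengths it creates, and the types and labels of the remaining pieces. If the first step merges the circles $i$ and $j$, there is a single remaining piece, and we write $u_{ij}$ for the value of $u$.

Suppose $n^+\ge2$ and the first step splits the circle $i$. By connectedness, some remaining piece has as inputs one of the two new circles and a boundary $j\ne i$. Let $w$ be a vertex of this piece, and switch $w$ second. By Remark \ref{rem_positive}, with positive conditional probability $w$ merges these two circles. Then $\{1,w\}$ is a piece of type $(0,2,2)$. The function $u$ is constant on its moduli space, and on a part of positive measure of that space the chord $1$ merges $i$ and $j$. Hence $u=u_{ij}$. If $n^+\ge3$, the same argument with a piece of type $(0,3,1)$ gives $u_{ij}=u_{jl}$ for distinct $i,j,l$. So $u$ is constant.

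Suppose finally $n^+=n^-=1$. The first step splits the circle into lengths $y$ and $d-y$, and there is a single remaining piece. So $u$ is a function of $y$. With positive conditional probability the chord $2$ merges the two circles. Then $\{1,2\}$ is a piece of type $(1,1,1)$, whose outside parameters do not involve $y$. So $u$ does not depend on $y$.
\end{proof}

\section{Deformations of covers over $p$-adic fields:}\label{sec_padic}

For each prime $p$ we fix an embedding $\overline\Q\subset\C_p$, with $|p|=1/p$.

\subsection{A bound for the radii of a finite map}

Let $\pi:Z\to\A^r$ be a finite map of degree $D$ over $\Q$, with $Z$ normal of pure dimension $r$. Let $x\in\pi^{-1}(0)$ be a point where $\pi$ is \'etale. We denote by $r_p(x)$ the largest $\rho\le1$ such that the local inverse of $\pi$ at $x$ converges on the open $p$-adic polydisc of radius $\rho$.

We call \textit{generic polydisc} an open unit polydisc, over an extension of $\Q_p$, whose center has integral coordinates with residues algebraically independent over $\mathbb F_p$.

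\begin{lem}\label{lem_radii}
Assume the following.
\begin{enumerate}
\item The branch locus of $\pi$ meets the open unit polydisc at $0$ only along rational hyperplanes through $0$. The monodromy around $0$ in a generic line through $0$ has order dividing $N$.
\item Over every generic polydisc, $\pi$ has at least $G$ distinct sections.
\end{enumerate}
Then, summing over the \'etale points of $\pi^{-1}(0)$,
\[
\sum_x\log\frac1{r_p(x)}\le2N(D-G)\log D .
\]
\end{lem}

\begin{proof}
Let $\Omega$ be the completion of $\Q_p(a_1,\dots,a_r)$ for the Gauss norm, and let $\mathcal O$ be its valuation ring. We will enlarge $\Omega$ by finite extensions. Pull back $\pi$ by the map $\sigma\mapsto\sigma^N(a_1,\dots,a_r)$. Let $A$ be the integral closure of $\mathcal O[\sigma]$ in the resulting algebra of degree $D$ over $\Omega(\sigma)$. It is normal of dimension two, hence finite and flat over $\mathcal O[\sigma]$. By the reduced fiber theorem \cite{BLR}, we may assume that its special fiber is geometrically reduced. Then $A$ is compatible with further extensions of $\Omega$.

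Let $\delta\in\mathcal O[\sigma]$ be the discriminant of $A$. By the first assumption, the cover is \'etale over the whole disc $|\sigma|<1$, including $\sigma=0$. So $\delta$ has no zero in this disc, and $|\delta(0)|$ is the Gauss norm of $\delta$.

\textit{Step 1: the discriminant is not too small.} Choose a root of unity $b$ such that $\delta$ has no zero in the disc $|\sigma-b|<1$, and such that $A$ is smooth over $\mathcal O$ above the reduction of $b$. Only finitely many residue classes are excluded. Then $|\delta(0)|=|\delta(b)|$.

The preimage of the disc $|\sigma-b|<1$ is a union of open unit discs. On each of them $\sigma-b=q(t)$, where $q\in\mathcal O[[t]]$ has Weierstrass degree $e\le D$. The derivative $q'$ has no zero, so $|q'(t)|$ is constant and equal to the largest absolute value of its coefficients. Thus $|q'(t)|\ge|e|\ge1/D$, and $|q'(t)|=1$ if $e=1$. By the second assumption, at least $G$ of the discs have $e=1$. Since $|\delta(b)|$ is the product of the $|q'(t)|$ over the $D$ points above $b$, we get
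\begin{equation}\label{eq_disc}
|\delta(0)|\ge D^{-(D-G)}.
\end{equation}

\textit{Step 2: conductors.} We may assume that the $D$ points $y$ above $\sigma=0$ are rational. Then $A_0=A/\sigma A$ is a subring and a lattice in $\Omega^D$. Write $\vol$ for the absolute value of the determinant of a basis of a lattice. We have $\vol(A_0)^2=|\delta(0)|$.

Let $A_0^\vee$ be the dual lattice for the standard pairing. The residue field is infinite, so there is $\beta\in A_0^\vee$ that maximizes all the $|\beta_y|$ simultaneously. Put $c_y=1/\beta_y$, and let $e_y$ be the idempotent of $y$. By duality, $c_ye_y\in A_0$. Moreover $\beta A_0\subset A_0^\vee$ and $\vol(A_0^\vee)=1/\vol(A_0)$. Comparing volumes gives
\begin{equation}\label{eq_cond}
{\prod}_y|c_y|\ge|\delta(0)|,\qquad|c_y|\le1 .
\end{equation}

Lift $c_ye_y$ to $\alpha\in A$. Then $\alpha^2-c_y\alpha\in\sigma A$. Over the disc $|\sigma|<|c_y|^2$, the function $w=\alpha/c_y$ therefore satisfies $|w(w-1)|<1$. The preimage of this disc splits into the two parts $|w|<1$ and $|w-1|<1$. The second part has degree one, so it is a section through $y$.

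\textit{Step 3: from the line to the polydisc.} An \'etale point $x$ gives a point $y$, and distinct $x$ give distinct $y$. Expand a regular function of $Z$ at $x$ as $\sum_jf_j(s)$, where $f_j$ is a homogeneous polynomial of degree $j$ over $\overline\Q$ in the coordinates of $\A^r$. By Step 2, the series $\sum_jf_j(a)\sigma^{Nj}$ converges for $|\sigma|<|c_y|^2$. But $|f_j(a)|$ is the Gauss norm of $f_j$. Hence $r_p(x)\ge|c_y|^{2N}$, and we conclude with \eqref{eq_disc} and \eqref{eq_cond}.
\end{proof}

\subsection{Application to Hurwitz spaces}

\paragraph{The Hurwitz space:}
Let $H$ be the coarse moduli space over $\Q$ of maps $f:C\to\Pp$ of genus $g$, with labeled zeros and poles of orders $L$, and with $k$ other labeled critical points, all simple. The critical values $\lambda_v$ are allowed to coincide. They are local coordinates on the deformation space of $f$. They define an \'etale map $H\to\Gm^k$, which is finite of degree $D=\#\Nc$ outside the diagonals \cite{Ful}. Its fiber over $(1,\dots,1)$ is $E$, compatibly with the Galois action.

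We use the coordinates $s_v=\lambda_v-1$, and we let $\pi:Z\to\A^k$ be the normalization of $\A^k$ in $H$. Then $H$ is open in $Z$, so $r_p(x)$ is defined for $x\in E$.

\paragraph{Tame covers:}
For an odd prime $p$, let $G_p$ be the number of elements of $\Nc$ whose widths are all prime to $p$. Put $G_2=0$.

\begin{lem}\label{lem_tame}
Over every generic polydisc, $\pi$ has at least $G_p$ distinct sections.
\end{lem}

\begin{proof}
Let $p$ be odd. A tame cover deforms uniquely along any deformation of the pointed base curve, in equal or mixed characteristic \cite{SGA,Ful,Wew1}. So it suffices to find $G_p$ non-isomorphic tame covers at a generic configuration of branch points in characteristic $p$. For the same reason, it suffices to find them at any one configuration.

Work over a complete algebraically closed field of characteristic $p$, and take $0<|\lambda_1|<\dots<|\lambda_k|$. Cover $\Gm$ by $k$ annuli, the $j$-th containing $\lambda_j$, so that consecutive ones overlap in a smaller annulus. Over $\C$, the restriction of an element of $\Nc$ to the $j$-th annulus consists of cyclic covers and of one pair of pants. These have the equations
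\[
w=t^{\ell}\qquad\text{and}\qquad\frac w{\lambda_j}=\Big(\frac{(a+b)^{a+b}}{a^ab^b}\,t^a(1-t)^b\Big)^{\pm1},
\]
where $\ell,a,b,a+b$ are widths. If the widths are prime to $p$, the same equations define tame covers in characteristic $p$. The pair of pants has one simple critical point, $t=a/(a+b)$, and it lies over $\lambda_j$. Over the overlaps, it splits into cyclic covers of degrees $a$, $b$ and $a+b$.

To glue these covers, we match the components over each overlap, and we choose one of $\ell$ isomorphisms for each matched pair of degree $\ell$. These choices and the automorphisms of the parts are the same as over $\C$. The glued covers extend over $0$ and $\infty$, and they are algebraic by rigid GAGA. An isomorphism between two of them restricts to each annulus. So we obtain $G_p$ non-isomorphic tame covers.
\end{proof}

\begin{prop}\label{prop_radii}
We have $r_p(x)=1$ for $p>d$, and
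\[
\sum_{x\in E}\ \sum_{p}\log\frac1{r_p(x)}\ll d^m\log^2d .
\]
\end{prop}

\begin{proof}
In the open unit polydisc, $\pi$ is branched only along the hyperplanes $s_v=s_w$. A loop around $0$ in a generic line is the full twist of the $k$ critical values. It conjugates the $k$ transpositions of the cover by their product, whose cycles have length at most $k+1$. So Lemma \ref{lem_radii} applies with $N=(k+1)!$ and $G=G_p$.

For $p>d$ we have $G_p=D$. A cover has $O(1)$ widths, and each has at most $\log_2d$ prime factors. Hence $\sum_p(D-G_p)\ll D\log d$. Finally $D\ll d^m$ by Lemma \ref{lem_count}.
\end{proof}

\section{An inequality for Galois invariant functions:}\label{sec_hodge}

Let $Y$ be a smooth projective curve over $\Q$, not necessarily connected. Let $s$ be a rational function on $Y$ defined over $\Q$. In this section, $E$ is any finite Galois stable set of simple zeros of $s$. We put $\C_\infty=\C$.

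Suppose that, for each place $p\le\infty$ and each $x\in E$, the function $s$ has an analytic section through $x$ over the disc $|s|_p<r_p(x)$. Here $0<r_p(x)\le1$, and $r_p(x)=1$ for almost all $p$. Let $U_{x,p}$ be the image of this section. For fixed $p$ these discs are pairwise disjoint, because two sections that meet agree near the meeting point, hence at $s=0$. Put
\[
\Sigma=\sum_{x\in E}\ \sum_{p\le\infty}\log\frac1{r_p(x)} .
\]

\begin{prop}\label{prop_sieve}
Let $c:E\to[-1,1]$ be invariant under $\Gal(\overline\Q/K)$. Let $h:E\to\R$ have sum zero on each connected component of $Y(\C)$. Let $\Phi$ be a continuous function in the Sobolev space $H^1(Y(\C))$ that equals $h(x)$ on each disc $U_{x,\infty}$. Then
\[
\Big|\sum_{x\in E}c(x)h(x)\Big|^2\le\frac2\pi\,[K:\Q]\ \Sigma\int_{Y(\C)}|\nabla\Phi|^2 .
\]
\end{prop}

\begin{proof}
Subtract from $c$ its mean on each geometric component. This does not change $\sum ch$, and the new function $c_x$ is still invariant, with $|c_x|\le2$. The real divisor $\Delta=\sum c_x\,x$ is defined over $K$ and has degree zero on each component.

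Let $W$ be the potential of $\Delta$ at the place $p$, on $Y(\C)$ or on the Berkovich curve \cite{Thu}. It is harmonic outside $E$, and $W+c_x\log|s|_p$ is harmonic near $x$. Put
\[
\langle\Delta\rangle_p=\sum_xc_x\,\big(W+c_x\log|s|_p\big)(x).
\]
This is N\'eron's local pairing of $\Delta$ with itself, computed with the local parameter $s$ \cite[\S5]{Gross}. By the theorem of Faltings and Hriljac \cite{Fal,Hri}, the sum of the local pairings is a negative multiple of the N\'eron--Tate height of $\Delta$. Hence
\begin{equation}\label{eq_FH}
\sum_{p\le\infty}\ \sum_{\iota:K\to\C_p}\langle\iota\Delta\rangle_p\le0 .
\end{equation}

Choose radii $\rho_x<r_p(x)$. Let $\omega_x$ be the equilibrium measure of the disc $|s|_p\le\rho_x$ in $U_{x,p}$. It is the uniform measure on the circle if $p=\infty$, and the Dirac mass at the boundary point if $p$ is finite. Put $\omega=\sum c_x\omega_x$. The potential $W_\omega$ of $\omega$ is obtained from $W$ by subtracting $c_x\log^+(\rho_x/|s|_p)$ on each $U_{x,p}$. The discs are disjoint, and $W_\omega$ is harmonic inside each smaller disc. The mean value property gives
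\[
\langle\Delta\rangle_p=\mathcal I_p+\sum_xc_x^2\log\rho_x,\qquad\mathcal I_p=\int W_\omega\,d\omega .
\]
The number $\mathcal I_p$ is non-negative. For finite $p$ it is the Dirichlet energy of $W_\omega$ on a finite metric graph. For $p=\infty$ it is $\frac1{2\pi}\int|\nabla W_\omega|^2$.

The same holds for each $\iota\Delta$, which is also supported on $E$ with coefficients bounded by $2$. Insert these formulas in \eqref{eq_FH}, and drop all the energies except the Archimedean one of $\Delta$. Letting $\rho_x\to r_p(x)$ gives $\limsup\mathcal I_\infty\le4[K:\Q]\Sigma$. Finally,
\[
\sum_xc_xh(x)=\int\Phi\,d\omega=\frac1{2\pi}\int\nabla\Phi\cdot\nabla W_\omega,
\]
and we conclude by the Cauchy--Schwarz inequality.
\end{proof}

\section{Equidistribution of directed ribbon graphs:}\label{sec_dessins}

We return to the set $E$ of integer points of $\Mh(L)$, with $d\to\infty$, $L/d\to L_\infty$ positive, and $[K:\Q]\le d^{1/3}$.

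\subsection{Twists as monodromies of Hurwitz curves}

\paragraph{The curve $Y_I$:}
Fix a non-empty proper subset $I\subset\{1,\dots,k\}$. Consider the curve in $H$ defined by $\lambda_v=\lambda$ for $v\in I$ and $\lambda_v=1$ for $v\notin I$. Let $Y$ be its smooth compactification, and let $F:Y\to\Pp$ be the function $\lambda$. This map is defined over $\Q$, has degree at most $D$, and is unramified outside $\{0,1,\infty\}$. The points of $E$ are simple zeros of $s=F-1$.

Restricting the local inverse of $\pi$ to this line gives a section of $s$ through $x$ of radius $r_p(x)$. It lifts to $Y$ because a disc is normal. At infinity we take $r_\infty(x)=1/10$. Proposition \ref{prop_radii} then gives
\begin{equation}\label{eq_Sigma}
\Sigma\ll d^m\log^2d .
\end{equation}

\paragraph{The monodromy:}
Let $S$ be the set of edges of the graph $F^{-1}(\{|\lambda|=1\})$, oriented by increasing argument. We identify $x\in E$ with the edge leaving $x$. By Lemma \ref{lem_count},
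\begin{equation}\label{eq_S}
\#(S\setminus E)\le D-\#E\ll d^{m-1}.
\end{equation}
Let $T$ be the permutation of $S$ that sends an edge to the preceding one along the face over $|\lambda|<1$. It preserves the components of $Y(\C)$.

For $|\lambda|<1$, the part of a cover lying over $|\lambda|<|w|<1$ is a union of cylinders, one for each circle of $X_I$. Turning $\lambda$ once around $0$ shears each cylinder by one unit of length. So, for $x\in E$ and $j\in\Z$, the edge $T^jx$ belongs to $E$ exactly when $\tw_I^j(x)$ is defined, and then
\begin{equation}\label{eq_T}
T^jx=\tw_I^j(x).
\end{equation}

\begin{lem}\label{lem_energy}
Let $h$ be a function on $E$, extended by zero to $S$. There is a function $\Phi$, continuous and equal to $h(x)$ on each $U_{x,\infty}$, such that
\[
\int|\nabla\Phi|^2\ll\|h\|\,\|h-h\circ T\|,
\]
where $\|\cdot\|$ is the norm of $\ell^2(S)$.
\end{lem}

\begin{proof}
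In the flat metric $|dF/2\pi F|$, the edges have length one and the faces are half-infinite cylinders. On the graph, let $\Phi$ equal $h(x)$ within distance $1/4$ of $x\in E$, and $0$ within distance $1/4$ of the other vertices. Let it be affine on the middle half of each edge. On the graph, the $L^2$ norm of $\Phi$ is $\ll\|h\|$ and that of its derivative $\Phi'$ is $\ll\|h-h\circ T\|$.

In each face, extend $\Phi$ independently of the height up to height $1/4$, and then as a bounded harmonic function. By Fourier series, the energy in a face is $\ll\|\Phi'\|_2^2+\|\Phi\|_2\|\Phi'\|_2$, with norms taken on its boundary circle. Each edge bounds two faces. We sum over the faces, and use the Cauchy--Schwarz inequality and $\|h-h\circ T\|\le2\|h\|$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_dessins}}

\begin{prop}\label{prop_limit}
For each $d$, let $c:E\to[-1,1]$ be invariant under $\Gal(\overline\Q/K)$. Every weak limit of the signed measures
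\[
\frac1{\#E}\sum_{x\in E}c(x)\,\delta_{x/d}
\]
is a constant multiple of $\mu_{L_\infty}$.
\end{prop}

\begin{proof}
By Lemma \ref{lem_count}, a weak limit has the form $u\,\mu_{L_\infty}$ with $|u|\le1$. Fix $I$, a real number $t$, and a Lipschitz function $\psi$ with compact support in $\Mh$. Put $j=\lfloor td\rfloor$. Define $\psi_d(x)=\psi(x/d)$ if both $x$ and $T^{-j}x$ are in $E$, and $\psi_d(x)=0$ for the other $x\in S$. The function
\[
h=\psi_d-\psi_d\circ T^j
\]
is supported on $E$ and has sum zero on each component of $Y(\C)$. Clearly $\|h\|^2\ll d^m$.

If $x/d$ is in the support of $\psi$, all the edges of $x$ have length $\gg d$. Then $T^{\pm1}x$ is in the same cell as $x$, and its edge lengths differ from those of $x$ by at most one. So $|\psi_d(x)-\psi_d(Tx)|\ll1/d$, except when one of $x$, $Tx$, $T^{-j}x$, $T^{1-j}x$ is outside $E$. With \eqref{eq_S}, this gives
\[
\|h-h\circ T\|^2\le4\|\psi_d-\psi_d\circ T\|^2\ll d^{m-1}.
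\]
Proposition \ref{prop_sieve}, Lemma \ref{lem_energy} and \eqref{eq_Sigma} now give $|\sum ch|^2\ll[K:\Q]\,d^{2m-1/2}\log^2d$. Therefore
\[
\frac1{\#E}\Big|\sum_{x\in E}c(x)h(x)\Big|\ll d^{-1/12}\log d .
\]
By \eqref{eq_S} and \eqref{eq_T}, we have $h(x)=\psi(x/d)-\psi(\tw_I^{j/d}(x/d))$ outside $O(d^{m-1})$ points. The map $(t',x')\mapsto\tw_I^{t'}(x')$ is continuous at $(t,x)$ for $\mu_{L_\infty}$-almost every $x$. So we can pass to the limit, and we get
\[
\int u\,(\psi-\psi\circ\tw_I^t)\,d\mu_{L_\infty}=0 .
\]
Thus $u$ is invariant under all the twist flows. It is constant by Proposition \ref{prop_ergodic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_dessins}]
Suppose that the average in the theorem stays away from zero along a sequence of pairs $(L,K)$. We may assume that $L/d\to L_\infty$, which has positive entries. Let $c(x)$ be the sign of the quantity inside the absolute value. It is constant on orbits, so the average equals
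\[
\frac1{\#\D(L)}\sum_{x\in\D(L)}c(x)\Big(\varphi(x/d)-\int\varphi\,d\mu_{L/d}\Big).
\]
By Lemma \ref{lem_count}, we can lift $c$ to $E$ and average over $E$, with an error $o(1)$. By Proposition \ref{prop_limit}, along a subsequence this average tends to a constant times $\int(\varphi-\int\varphi\,d\mu_{L_\infty})\,d\mu_{L_\infty}=0$. This is a contradiction.
\end{proof}

\section{Equidistribution of square-tiled surfaces:}\label{sec_origami}

We now put $k=2g-2$ and $m=4g-3$. Let $E$ be the set of surfaces of $\Sc(d)$ with labeled zeros. They are the points of area at most $d$ whose period coordinates lie in $\Z[i]$. We use the following known facts.
\begin{enumerate}
\item We have $\#E\asymp d^m$, and $E/\sqrt d$ equidistributes for the Lebesgue measure on the locus of area at most one \cite{EO,Zor}. The orbifold locus is closed and null, so $E\to\Sc(d)$ is $k!$-to-one outside $o(d^m)$ points.
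\item The number $D$ of connected covers of a torus, of degree at most $d$ and with $k$ fixed distinct simple branch points, is $O(d^m)$ \cite{EO}.
\item The absolute period foliation of $\Hc_1$ is ergodic for $\nu$ \cite{McM,CDF}, \cite[Theorem 1]{Ham}. Its leaves are obtained by moving the zeros while keeping the absolute periods fixed.
\end{enumerate}

\paragraph{The $p$-adic radii:}
We let the base curve vary, so that it can degenerate. Let $\T_\theta$ be the curve $y^2=x(x-1)(x-\theta)$, so that $\T=\T_{-1}$. Let $B$ be the variety of tuples $(\theta,P_1,\dots,P_k)$ with $\theta\ne0,1$ and $P_v\in\T_\theta$. Let $H\to B$ be the Hurwitz space of connected covers of $\T_\theta$, of degree at most $d$, with $k$ labeled simple critical points lying over the $P_v$. It is \'etale of generic degree $D$, and $E$ is its fiber over $(-1,O,\dots,O)$.

The function $z=x/y$ has degree two on $\T_\theta$ and has a simple zero at $O$. We use the coordinates
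\[
s_0=(\theta+1)/2,\qquad s_v=z(P_v).
\]
Let $\pi:Z\to\A^{k+1}$ be the normalization of $\A^{k+1}$ in $H$. It has degree $2^kD$. We check the assumptions of Lemma \ref{lem_radii}.

The function $z$ is branched at the zeros of $(1+(1+\theta)z^2)^2-4\theta z^4$, and $\T_\theta$ is singular for $s_0\in\{1/2,1\}$. For every prime $p$, these loci avoid the open unit polydisc. So $\pi$ is branched there only along the hyperplanes $s_v=s_w$ with $v,w\ge1$. In a generic line, the $P_v$ gather near the two zeros of $z$, and the monodromy is the full twist of each cluster. Its order again divides $(k+1)!$.

Place the branch points at distinct heights on the torus. A cover then has $3g-3$ maximal horizontal cylinders, and we call their circumferences its widths. Define $G_p$ as before. The proof of Lemma \ref{lem_tame} applies to a Tate curve $\Gm/q^\Z$ in characteristic $p$, with $|q|<|\lambda_1|<\dots<|\lambda_k|=1$. The only change is that the $k$ annuli are arranged cyclically. Since $B$ is irreducible modulo $p$, we get $G_p$ tame covers at its geometric generic point. The preimage in $B$ of a generic polydisc consists of $2^k$ polydiscs when $p$ is odd. So $\pi$ has at least $2^kG_p$ sections over it. As in Proposition \ref{prop_radii}, we conclude that $r_p(x)=1$ for $p>d$ and that
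\[
\sum_{x\in E}\sum_p\log\frac1{r_p(x)}\ll d^m\log^2d .
\]

\paragraph{Moving one zero:}
Fix $v$. Let $Y$ be the smooth compactification of the curve in $H$ defined by $\theta=-1$ and $P_w=O$ for $w\ne v$. Put $F=P_v:Y\to\T$ and $s=z\circ F$. The map $F$ has degree at most $D$ and is unramified outside the origin. We take for $r_\infty(x)$ a small absolute constant. The bound \eqref{eq_Sigma} then holds for $(Y,s,E)$.

Apart from finitely many points, $Y(\C)$ consists of translation surfaces with labeled zeros. In period coordinates it is a union of complex lines. They are directed by the integer vector $\xi_v$ that moves the zero $v$ and fixes the absolute periods and the other zeros.

Take a period chart contained in the locus of area less than one, and a smooth function $\psi$ with compact support in it. Let $t\in\C$ be small, and let $j\in\Z[i]$ be a nearest point to $t\sqrt d$. Put
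\[
\Phi_0(y)=\psi\big(y/\sqrt d\big)-\psi\big((y+j\xi_v)/\sqrt d\big),
\]
extended by zero outside the dilated chart. Let $h$ be the restriction of $\Phi_0$ to $E$. Translation by $j\xi_v$ preserves the integer points and the components of $Y(\C)$. So $h$ has sum zero on each component.

Fix a smooth map $\epsilon:\C/\Z[i]\to\C$ with $\epsilon(P)=-P$ near $0$, and put
\[
\Phi(y)=\Phi_0\big(y+\epsilon(F(y))\,\xi_v\big).
\]
This function equals $h(x)$ on $U_{x,\infty}$. In the flat metric pulled back from the torus, its gradient is $O(d^{-1/2})$ and the area of $Y(\C)$ is at most $D$. So $\int|\nabla\Phi|^2\ll d^{m-1}$. For every $c:E\to[-1,1]$ invariant under $\Gal(\overline\Q/K)$, Proposition \ref{prop_sieve} gives
\begin{equation}\label{eq_rel}
\frac1{\#E}\Big|\sum_{x\in E}c(x)h(x)\Big|\ll[K:\Q]^{1/2}\,d^{-1/2}\log d .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_origami}]
As before, let $c(x)$ be the sign of the quantity inside the absolute value, and lift it to $E$. Along a subsequence, the measures $\frac1{\#E}\sum c(x)\delta_{x/\sqrt d}$ converge weakly. The limit has a bounded density $u$ with respect to the Lebesgue measure on the locus of area at most one. This density does not depend on the labels of the zeros, because $c$ does not.

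By \eqref{eq_rel}, in each period chart $u$ is invariant under small translations by $t\xi_v$, for every $v$. These vectors span the tangent space of the absolute period foliation. By ergodicity, $u$ is a function of the area alone. The function $y\mapsto\varphi(\bar y)-\int\varphi\,d\nu$ has integral zero on each level of the area, so its integral against $u$ vanishes. This integral is the limit of the average in the theorem along the subsequence. Every sequence of pairs $(d,K)$ with $d\to\infty$ and $[K:\Q]\le d^{1/3}$ has such a subsequence, which proves the theorem.
\end{proof}

\end{document}
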